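# Topological symplectic manifolds: Chern classes and Hofer's question on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sphere $S^{2n}$ has no topological symplectic structure when $n=2$ or $n\ge4$. This answers Hofer's question for every sphere except $S^6$. We also prove that topological symplectic manifolds of every dimension have rational Chern classes, and that symplectic homeomorphisms preserve them.

## 1. Introduction

A *symplectic homeomorphism* between open subsets of $\mathbb C^n$ is a homeomorphism that is locally a uniform limit of smooth symplectic embeddings. A *topological symplectic manifold* is a manifold with an atlas whose transition maps are symplectic homeomorphisms. Hofer asked whether any sphere other than $S^2$ has such an atlas; see [MS, Problem 41] and [CZ, §1.1].

**Previous results.** Cristofaro-Gardiner and Zhang [CZ] proved that a topological symplectic 4-manifold has a canonical bi-Lipschitz structure. Using Donaldson–Sullivan [DS], they obtained the first non-existence and non-uniqueness results for topological symplectic structures. Their theorem excludes no smoothable manifold, and it cannot distinguish two symplectic forms on one smooth manifold. Its conclusion is automatic outside dimension four, by Sullivan [Su].

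Joksimović [J] proved that $S^{2n}$, $n\geq 2$, has no symplectic *Lipschitz* atlas. Without that regularity assumption, Hofer's question was, to my knowledge, open for every $n\ge2$.

**New results.**

**Theorem A.** *If $n=2$ or $n\ge4$, then $S^{2n}$ admits no topological symplectic structure. For $n\ge4$, neither does any closed simply connected $2n$-manifold with the $\mathbb F_3$-homology of a sphere.*

**Theorem B.** *One can assign to every topological symplectic manifold $M$ classes $c_j(M)\in H^{2j}(M;\mathbb Q)$ such that:*

1. *they are preserved by symplectic homeomorphisms and by restriction to open sets;*
2. *they are the usual rational Chern classes when $M$ is smooth symplectic;*
3. *they determine the rational Pontryagin classes of the topological manifold $M$ by the usual formula.*

In particular, a homeomorphism of smooth symplectic manifolds that is only *locally* a limit of symplectic maps preserves rational Chern classes. This is a symplectic analogue of Novikov's theorem.

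**Corollary C.** *For all $n,k\ge2$ there is a closed smooth $2n$-manifold with $k$ symplectic forms, no two of which are symplectically homeomorphic, even after deforming the forms.*

*Proof.* Smith [Sm] constructed a closed simply connected 4-manifold with $k$ symplectic forms whose first Chern classes have pairwise different divisibilities. Take its product with $T^{2n-4}$. The divisibilities are unchanged and $H^2(\,\cdot\,;\mathbb Z)$ is torsion free, so Theorem B applies. ∎

So already in dimension four, a topological symplectic structure carries more information than the bi-Lipschitz structure of [CZ], for both existence and uniqueness.

I do not settle the case of $S^6$. The obstruction found here is of almost complex type, and $S^6$ is almost complex. Also, the construction in Theorem B involves one universal choice, and I do not claim that properties 1–3 determine the classes.

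**Method.** Let $\Phi$ be a symplectomorphism of $\mathbb C^n$, and let $a\neq0$ be a harmonic $\mathbb C^n$-valued $(0,1)$-form on a closed Riemann surface. The equation $\bar\partial(\Phi\circ u)=a$ has no solution. We show that a localized version still has no solution when, on part of the surface, $\Phi$ is replaced by a $C^0$-close symplectic map. The required closeness does not depend on any derivative bound. Automorphisms of the surface then turn families of symplectic homeomorphisms into *equivariant* maps of spheres.

Several ideas are borrowed. Unsolvable Cauchy–Riemann equations go back to Gromov [Gr], and changing the chart across a seam resembles the quilts of [WW]. The fixed point formulation follows the Beltrami approach of [ST], and the equivariant finite-dimensional reduction follows [BF]. The last step is a variant of the Adams–Atiyah argument [AA].

Throughout, $V=\mathbb C^n$ has its standard form $\omega$, and $B_r\subset V$ is the closed ball of radius $r$.

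## 2. Families of germs

Let $Z$ be a locally compact Hausdorff space. A *family of germs* over $Z$ is a continuous map $(b,v)\mapsto\varphi_b(v)\in V$, defined near $Z\times\{0\}\subset Z\times V$, with each $\varphi_b$ injective and $\varphi_b(0)=0$. Families that agree near $Z\times\{0\}$ are identified.

A family is *smooth* if the $\varphi_b$ are symplectic embeddings depending continuously on $b$ in the $C^\infty$ topology. For compact $Z$, a family is *approximable* if, for some $r>0$, it is a uniform limit on $Z\times B_r$ of smooth families defined there. Let $\mathcal G_n(Z)$ be the set of families that are approximable over a compact neighbourhood of each point of $Z$.

This set is a group under composition. For inverses, note that by degree theory the images of good approximants contain a fixed ball. On that ball their inverses converge uniformly, by compactness and injectivity of the limit.

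A *$\mathcal G_n$-bundle* is a microbundle with local trivializations whose transition functions lie in $\mathcal G_n$. If $M$ has a topological symplectic atlas $\{\kappa_i\}$, its tangent microbundle $\tau_M$ has transition functions
$$g_{ij}(p)(v)=\kappa_i\kappa_j^{-1}(\kappa_j(p)+v)-\kappa_i(p).$$
If $h^\nu\to\kappa_i\kappa_j^{-1}$ locally, then $h^\nu(\kappa_j(p)+v)-h^\nu(\kappa_j(p))$ approximates $g_{ij}$. So $\tau_M$ is a $\mathcal G_n$-bundle, naturally with respect to symplectic homeomorphisms.

**Lemma 2.1.** *Over a closed disc, every element of $\mathcal G_n$ is approximable and every $\mathcal G_n$-bundle is trivial.*

*Proof.* Regard the disc as a cube. Suppose a box is cut into two boxes $J_1,J_2$ along a common face, and let $p$ retract $J_2$ onto that face. Suppose $\varphi^{i,\nu}\to\varphi$ over $J_i$. Replace $\varphi^{2,\nu}_b$ by
$$\varphi^{2,\nu}_b\circ(\varphi^{2,\nu}_{p(b)})^{-1}\circ\varphi^{1,\nu}_{p(b)}.$$
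On a smaller ball this still converges to $\varphi_b$, and it agrees with $\varphi^{1,\nu}$ over the face. So $\varphi$ is approximable over $J_1\cup J_2$.

The same formula patches two trivializations. The patched trivialization is compatible with the bundle charts by what was just proved. Now subdivide the cube finely and reassemble it one coordinate direction at a time. ∎

We also need the standard extension-after-restriction principle, with parameters.

**Lemma 2.2.** *A smooth family over a closed disc, defined on $B_3$, agrees on $B_1$ with a $C^\infty$-continuous family of symplectomorphisms of $V$ supported in a common compact set.*

*Proof.* The disc is contractible and $Sp(2n,\mathbb R)$ is connected. So we can choose a continuous family of smooth paths from the identity to $d\varphi_b(0)$. Follow these by the paths $v\mapsto\varphi_b(tv)/t$, $0\le t\le1$. The resulting isotopies of $B_2$ are generated by Hamiltonians on the moving images, which we normalize to vanish at $0$. Multiply them by a cutoff function that equals $1$ near $B_1$ and is transported by the isotopy, and take the flows. ∎

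## 3. The Cauchy–Riemann construction

### 3.1. Setup

Let $\Sigma$ be a closed Riemann surface of positive genus, and let $G$ be a finite group of automorphisms of $\Sigma$. Fix an invariant conformal metric of area one. Let $\mathcal H$ be the Hilbert space of $V$-valued $(0,1)$-forms of class $L^2$. Hodge theory gives
$$\mathcal H=W\oplus\mathcal H_0,\qquad W=H^{0,1}(\Sigma)\otimes_{\mathbb C} V,\qquad\mathcal H_0=\bar\partial\,W^{1,2}(\Sigma,V).$$
For $f\in\mathcal H$, let $Pf$ be the function of mean zero such that $\bar\partial Pf$ is the $\mathcal H_0$-component of $f$. Put $T=\partial P$.

For a $V$-valued 1-form $\eta$ and an oriented orthonormal frame $e_1,e_2$,
$$|\eta^{1,0}|^2-|\eta^{0,1}|^2=2\omega(\eta(e_1),\eta(e_2)).\tag{1}$$
Since $\int u^*\omega=0$ for all $u\in W^{1,2}(\Sigma,V)$, it follows that $\|T\|\le1$.

Write a symplectic matrix as $A=A'+A''$, with $A'$ complex linear and $A''$ antilinear. Then $A'A'^*-A''A''^*=1$. Hence $A'$ is invertible and $\|A'^{-1}A''\|<1$. So if $A(z)$ is a bounded measurable field of symplectic matrices on $\Sigma$, the real linear operator $A'+A''T$ on $\mathcal H$ is invertible. The norm of its inverse is bounded in terms of $\sup\|A\|$. Moreover,
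$$(A\,du)^{0,1}=(A'+A''T)\,\bar\partial u.\tag{2}$$

Two devices will localize the problem near $0\in V$.

*Centering.* For $w\in L^2(\Sigma,V)$, the function $c\mapsto\int\sqrt{1+|w-c|^2}$ is strictly convex and proper. Its unique minimum point $m(w)$ depends continuously on $w$. For $f\in\mathcal H_0$ put $u_f=Pf-m(Pf)$. Then
$$\bar\partial u_f=f,\qquad\int_\Sigma\theta(u_f)=0,\qquad\text{where }\theta(v)=\frac v{\sqrt{1+|v|^2}}.\tag{3}$$

*Cutoff.* Fix a smooth $\chi:V\to[0,1]$ that equals $1$ on $B_{1/8}$ and is supported in $B_{1/4}$. Put
$$\lambda(u)=\max\Big(0,\;2\int_\Sigma\chi(u)-1\Big).$$

Now let $\Phi$ be a compactly supported symplectomorphism of $V$, let $\Omega\subset\Sigma$ be measurable, and let $a\in W$. For $f\in\mathcal H_0$ define
$$K_{\Phi,\Omega,a}(f)=\lambda(u_f)\,(A'+A''T)^{-1}a,\qquad A(z)=\begin{cases}d\Phi(u_f(z))&z\in\Omega,\\1&z\notin\Omega.\end{cases}\tag{4}$$

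### 3.2. The key estimate

**Lemma 3.1.**

*(a) If $a\ne0$, then $K_{\Phi,\Sigma,a}$ has no fixed point in $\mathcal H_0$.*

*(b) For every $\ell$ there is $\delta_0>0$, independent of $\Phi$, with the following property. Suppose that $0<\|a\|=\delta\le\delta_0$, that $\Omega$ has perimeter at most $\ell$, and that $|\Phi-\mathrm{id}|\le\delta^2$ on $B_1$. Then $K_{\Phi,\Omega,a}$ has no fixed point in $\mathcal H_0$.*

*Proof.* Let $f$ be a fixed point. Write $u=u_f$, $\lambda=\lambda(u)$ and $\eta=A\,du$. By (2), $\eta^{0,1}=\lambda a$. Since $A$ is symplectic, the right side of (1) is the same for $\eta$ as for $du$, so it integrates to zero. Therefore
$$\|\eta\|_{L^2}=\sqrt2\,\lambda\|a\|.\tag{5}$$
If $\lambda=0$, then $u$ is constant. By (3), $u=0$, so $\lambda=1$, which is absurd. Hence $\lambda>0$.

In case (a) we get $\bar\partial(\Phi\circ u)=\lambda a$, contradicting $W\cap\mathcal H_0=0$.

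In case (b), let $C$ denote constants independent of $\Phi,\Omega,a$ and $\delta$. Let $Y=\Phi\circ u$ on $\Omega$ and $Y=u$ elsewhere. By degree theory $\Phi(B_1)\supset B_{1/2}$, so $\Phi^{-1}(B_{1/2})\subset B_1$. Thus for any fixed smooth function $h$ supported in $B_{1/2}$, we have $|h\circ\Phi-h|\le C\delta^2$ on *all* of $V$.

Write $h(Y)=h(u)+1_\Omega\, g$, where $g=h(\Phi\circ u)-h(u)\in W^{1,2}\cap L^\infty$. Mollifying $g$ shows that $d(1_\Omega g)-1_\Omega\,dg$ is a measure of mass at most $\ell\|g\|_\infty$. So, as distributions,
$$d(h(Y))=dh(Y)\,\eta+\mu_h,\qquad|\mu_h|(\Sigma)\le C\delta^2.\tag{6}$$
By (5), (6) and the Poincaré inequality for functions of bounded variation,
$$\int_\Sigma\Big|h(Y)-\int_\Sigma h(Y)\Big|\le C\delta.\tag{7}$$

*First, $Y$ rarely leaves $B_{1/4}$.* Since $\lambda>0$, we have $\int\chi(u)>1/2$. Hence $\int\chi(Y)\ge1/4$ for small $\delta$. The function $\chi(Y)$ vanishes on $\Gamma=\{|Y|\ge1/4\}$. So (7) with $h=\chi$ gives $|\Gamma|\le C\delta$.

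*Second, $\lambda\ge1/2$.* Fix a smooth map $\iota:V\to V$ that is supported in $B_{1/2}$ and equals the identity on $B_{1/4}$. Let $c=\int\iota(Y)$. Off $\Gamma$ we have $\iota(Y)=Y$ and $|Y-u|\le\delta^2$. So (7) gives $\int_{\Sigma\setminus\Gamma}|u-c|\le C\delta$. Since $\theta$ is bounded and Lipschitz, (3) gives $|\theta(c)|\le C\delta$, and so $|c|\le C\delta$. Hence $\int_{\Sigma\setminus\Gamma}|u|\le C\delta$ and $\int\chi(u)\ge1-C\delta$. Thus $\lambda\ge1/2$ for small $\delta$.

*Finally,* pair (6), for $h=\iota$, with $a$. The left side gives zero because $d^*a=0$. Also $d\iota(Y)=1$ off $\Gamma$, and $\|a\|_\infty\le C\delta$ because $W$ is finite dimensional. Therefore
$$\tfrac12\delta^2\le\lambda\delta^2=\langle\eta,a\rangle\le C\delta\big(|\Gamma|^{1/2}\|\eta\|_{L^2}+\delta^2\big)\le C\delta^{5/2}.$$
This is false for small $\delta$. ∎

### 3.3. Admissible families

For a compact space $Z$, an *admissible family over $Z$* is a continuous map $K:Z\times\mathcal H_0\to\mathcal H$ such that:

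- its image is bounded;
- it maps $Z\times\{\|f\|\le R\}$ into a compact set, for each $R$;
- $K(z,f)\ne f$ for all $(z,f)$.

A *homotopy* is an admissible family over $Z\times[0,1]$. Any map $Z\to W\setminus0$ is an admissible family that does not depend on $f$.

The maps (4) form a continuous family satisfying the first two conditions whenever $a$, $1_\Omega\in L^1$ and $\Phi$ vary continuously over $Z$, with $\Phi$ as in Lemma 2.2. Indeed, the right side of (4) is continuous in these data and in $u_f\in L^2$. This is because bounded convergence in measure of $A$ gives strong convergence of the operators $A'+A''T$, and hence of their uniformly bounded inverses. The map $f\mapsto u_f\in L^2$ is compact by Rellich's theorem.

Let $D$ be a closed disc, and let
$$\varphi\in\mathcal G_n(D),\qquad\varphi_b=\alpha_b\in U(n)\ \text{ for }b\in\partial D.\tag{8}$$
By Lemma 2.1, after conjugating by a dilation we may assume that $\varphi$ is a uniform limit of smooth families on $D\times B_3$, and that (8) holds on $B_3$. We freely attach collars to $D$, extend $\varphi$ constantly along them, and call the result $D$ again. The group $G$ acts trivially on $D$.

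**Proposition 3.2.** *Let $S\subset W$ be the sphere of sufficiently small radius $\delta$. There is a $G$-equivariant admissible family $K$ over $D\times S$ with $K(b,a,f)=\alpha_b^{-1}a$ for $b\in\partial D$.*

*Proof.* For $0\le t\le1$, let $\Omega_t$ be the union of the open balls of radius $2t\operatorname{diam}\Sigma$ about the points of one $G$-orbit. These sets are invariant and vary continuously in measure from $\emptyset$ to $\Sigma$. Their perimeters have a common bound $\ell$, since their boundaries lie in exponential images of circles. Take $\delta\le\delta_0(\ell)$.

By Lemma 2.2 there is a family $\Phi_b$ of compactly supported symplectomorphisms fixing $0$, with $|\Phi_b-\varphi_b|\le\delta^2$ on $B_1$. Over $D$ use $K_{\Phi_b,\Sigma,a}$. Over a collar $\partial D\times[0,1]$, attached along $t=1$, use
$$K_{\alpha_b^{-1}\Phi_b,\ \Omega_t,\ \alpha_b^{-1}a}.$$
The two formulas agree at $t=1$ because $\alpha_b$ is complex linear. The family is equivariant, and it is admissible by Lemma 3.1.

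At $t=0$ the family has the form
$$\kappa(f)\,\alpha_b^{-1}a,\qquad0\le\kappa\le1,\quad\kappa(0)=1.\tag{9}$$
Any continuous family of this form is admissible: a fixed point would lie in $W\cap\mathcal H_0=0$, and $0$ is not fixed. Attach a second collar on which $\kappa$ is deformed linearly to $1$. ∎

### 3.4. Finite-dimensional reduction

Let $K$ be as in Proposition 3.2, and take $R>\sup\|K\|$. By compactness, $\|K(b,a,f)-f\|$ has a positive lower bound $c$ on $\{\|f\|\le R\}$. Choose a finite-dimensional invariant complex subspace $F\subset\mathcal H_0$ such that orthogonal projection onto $W\oplus F$ moves the corresponding values of $K$ by less than $c$. Any larger $F$ also works.

Write $(K_W,K_F)$ for the projection of $K$. For $a\in S$, $t\in[0,1]$ and $f\in F$ with $\|f\|\le R$, put
$$\Theta_b(ta,f)=\big(tK_W(b,a,f),\ f-tK_F(b,a,f)\big).$$
This map is defined on a product of two balls. It does not vanish when $t=1$, by the choice of $F$, or when $\|f\|=R$, by the choice of $R$. Extend it from the boundary outwards by positive homogeneity.

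We obtain a proper $G$-map $\Theta:D\times(W\oplus F)\to W\oplus F$ satisfying
$$\Theta_b(0,f)=(0,f)\ \text{ for all }b,\qquad\Theta_b=\alpha_b^{-1}\oplus1\ \text{ for }b\in\partial D.\tag{10}$$
The same construction applies to a homotopy of admissible families relative to $\partial D\times S$, equivariant or not. For large $F$ it gives a proper homotopy through maps satisfying (10).

## 4. Chern classes

The groups $\mathcal G_n(\Delta^k)$ form a simplicial group, also denoted $\mathcal G_n$. It contains the singular complex of $U(n)$. Let $\mathcal G=\bigcup_n\mathcal G_n$, with inclusions $\varphi\mapsto\varphi\times\mathrm{id}$.

**Proposition 4.1.** *For odd $j$, the map $\pi_{2j-1}U\to\pi_{2j-1}\mathcal G$ is injective.*

*Proof.* An element of the kernel gives a family (8) with $\dim D=2j$ and $n\ge j$, where $\alpha$ represents the element. Let $E\to S^{2j}=D\cup D'$ be the complex vector bundle clutched by $\alpha^{-1}$. Write $c_j(E)=c\,\sigma$, where $\sigma$ generates $H^{2j}(S^{2j};\mathbb Z)$. By Bott's theorem it suffices to show that $c=0$.

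Let $N=3^m$. Let $\Sigma$ be the hyperelliptic curve $y^2=z^N-1$, with $G=\mathbb Z/N$ rotating $z$. Its holomorphic differentials have basis $z^{k-1}dz/y$ for $1\le k\le(N-1)/2$. Hence
$$H:=H^{0,1}(\Sigma)=L\oplus L^2\oplus\dots\oplus L^{(N-1)/2}$$
for a faithful character $L$.

Using $\Theta$ over $D$ and the identity over $D'$, we get a fibrewise proper $G$-map over $S^{2j}$,
$$\xi_0=(H\otimes V)\oplus F\ \longrightarrow\ \xi_1=(H\otimes E)\oplus F.$$
Let $G_0\subset G$ be the subgroup of order three, and split $\xi_i=\xi_i^{G_0}\oplus\nu_i$.

Our map is the identity on one fibre, and so is its restriction to the $G_0$-fixed subbundles. Both therefore preserve Thom classes in Borel equivariant cohomology. The Thom class of $\xi_i$ restricts to $e(\nu_i)$ times the Thom class of $\xi_i^{G_0}$. It follows that
$$e(\nu_0)=e(\nu_1)\quad\text{in }\ H_G^*(S^{2j};\mathbb Z)/N=(\mathbb Z/N)[w,\sigma]/(\sigma^2),\qquad w=c_1(L).$$

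The characters occurring in $\nu_i$ are of the form $L^k$ with $3\nmid k$, and
$$e(L^k\otimes E)=(kw)^n+c\,(kw)^{n-j}\sigma.$$
Each such $k$ is a unit modulo $N$, and $w$ is not a zero divisor. Comparing coefficients of $\sigma$ gives
$$c\sum_{1\le k\le(N-1)/2,\ 3\nmid k}k^{-j}\equiv0\pmod N.$$
Since $j$ is odd, $k^{-j}\equiv k\pmod3$. Since $(N-1)/2\equiv1\pmod3$, the sum is congruent to $1$ modulo $3$. Thus $3^m$ divides $c$ for every $m$, and $c=0$. ∎

*Proof of Theorem B.* First we show that $B\mathcal G$ is an H-space. Let $\mu:\mathcal G\times\mathcal G\to\mathcal G$ be the homomorphism in which the two factors act on the odd and even complex coordinates. On each copy of $\mathcal G_n$ it is the inclusion, conjugated by a permutation matrix. Unitary groups are connected, so each restriction of $\mu$ induces the identity on homotopy groups. Hence $B\mu$ is a homotopy equivalence on both axes, and $B\mathcal G$ is an H-space.

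It follows that $B\mathcal G$ is a homotopy retract of the loop space of its suspension. The rational Hurewicz map of a connected loop space is injective [MM, Appendix], so the same holds for $B\mathcal G$. By Proposition 4.1, for each odd $j$ some class in $H^{2j}(B\mathcal G;\mathbb Q)$ is nonzero on $\pi_{2j}BU$. Its restriction to $BU$ is a nonzero multiple of $\mathrm{ch}_j$ plus decomposable terms.

For even $j$, $\mathrm{ch}_j$ is a polynomial in the rational Pontryagin classes. These extend to the classifying space $B\mathrm{Top}$ of stable microbundles (Novikov; see [KS]), and so pull back to $B\mathcal G$.

By induction on degree, $H^*(B\mathcal G;\mathbb Q)\to H^*(BU;\mathbb Q)$ is onto. Fix once and for all a preimage of each $\mathrm{ch}_j$, taking the one from $B\mathrm{Top}$ for even $j$. Define universal classes $c_j$ from these by Newton's formulas.

Now let $M$ be topological symplectic. Consider pairs consisting of a singular simplex of $M$ and a $\mathcal G_n$-trivialization of the pullback of $\tau_M$ to it. By Lemma 2.1, these form a principal $\mathcal G_n$-bundle over the singular complex of $M$. It has a classifying map to $B\mathcal G_n$, unique up to homotopy [Ma, §21]. Pull back the universal classes along this map. Properties 1 and 3 hold by construction.

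If $M$ is smooth symplectic, Darboux charts reduce the bundle to the subgroup of smooth families. The derivative at $0$ is a weak equivalence from that subgroup to $Sp(2n,\mathbb R)\simeq U(n)$, by the rescaling $\varphi(tv)/t$. So the classifying map factors, up to homotopy, through the map to $BU(n)$ that classifies $TM$. This proves property 2. ∎

## 5. The hexagonal torus

From now on,
$$\Sigma=\mathbb C\Big/\Big(\mathbb Z\tfrac{2i}{\sqrt3}+\mathbb Z\big(1+\tfrac i{\sqrt3}\big)\Big),$$
with $G=\mathbb Z/3$ acting by rotations. Write $z=x+iy$. Then $x$ is well defined in $\mathbb R/\mathbb Z$, and its level sets are circles. Let $\bar u(x)$ denote the average of $u$ over these circles.

Identify the forms $\frac12f\,d\bar z$ and $\frac12g\,dz$ with the functions $f$ and $g$. Then $\bar\partial u=u_x+iu_y$ and $\partial u=u_x-iu_y$. The space $\mathcal H_0$ consists of the functions of mean zero. The space $W$ of constants is a copy of $V$, on which $G$ acts through a nontrivial character $L$. The sphere $S$ becomes $\{|a|=\delta'\}$, where $\delta'$ is a fixed multiple of $\delta$.

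**Proposition 5.1.** *Suppose $\alpha\equiv1$ in (8). The family $K$ of Proposition 3.2 can be chosen so that, forgetting the action, it is homotopic relative to $\partial D\times S$ to the map $(b,a)\mapsto\varphi_b^{-1}(a)$.*

*Proof.* We deform $K$ over the disc and the first collar. At $t=0$ every family below has the form (9), so each deformation extends over the second collar by the same linear interpolation. Continuity, boundedness and compactness follow as in §3.3, using also that $f\mapsto\bar u_f\in C^0$ is compact. We check that there are no fixed points.

Take $\delta$ so small that $2\delta^2<\delta'$, that $\delta'+4\delta^2<1/8$, and that $B_{2\delta'}\subset\varphi_b(B_{1/2})$ for all $b$. Then take $\Phi_b$ so close to $\varphi_b$ that, in addition,
$$|\Phi_b^{-1}(a)-\varphi_b^{-1}(a)|<|\varphi_b^{-1}(a)|\qquad(b\in D,\ a\in S).\tag{11}$$

**Step 1: replace the regions by strips.** Let $\Pi_t=\{0\le x<t\}$. The sets
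$$(\Pi_t\cap\Pi_s)\cup(\Omega_t\setminus\Pi_s),\qquad0\le s\le1,$$
deform $\Omega_t$ to $\Pi_t$. They equal $\emptyset$ for $t=0$ and $\Sigma$ for $t=1$. Their perimeters are uniformly bounded, and we take $\ell$ from the outset to be such a bound. Lemma 3.1 then gives an admissible homotopy.

Set $t=1$ over the original disc. Let $\Psi_x=\Phi_b$ for $0\le x<t$, and $\Psi_x=\mathrm{id}$ for $t\le x<1$. With $A=d\Psi_x(v)$, put
$$X(x,v)=A^{-1}a,\qquad q(x,v)=A'^{-1}A''.$$
Writing $u=u_f$, our family is now $\lambda(u)(1+qT)^{-1}(1+q)X$, with $q$ and $X$ evaluated at $(x,u)$.

**Step 2: average in $y$.** Put $v_s=(1-s)u+s\bar u$ and $q_s=(1-s)\,q(x,v_s)$. Consider the homotopy
$$\lambda(u)\,(1+q_sT)^{-1}(1+q_s)\,X(x,v_s).$$
At a fixed point, the function $p=u_x-\lambda(u)X(x,v_s)$ satisfies
$$p+iu_y=-q_s\,(p-iu_y).\tag{12}$$

We claim that $\int\omega(X(x,v_s),u_y)=0$. For $s=1$ this holds because $X(x,v_1)$ does not depend on $y$. For $s<1$ it holds because $\Psi_x$ is symplectic, so that
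$$(1-s)\,\omega(X(x,v_s),u_y)=\partial_y\,\omega(a,\Psi_x(v_s)).$$
Also $\int\omega(u_x,u_y)=0$. Hence $\int\omega(p,u_y)=0$, which means $\|p+iu_y\|=\|p-iu_y\|$.

Since $\sup\|q_s\|<1$, equation (12) forces $p=u_y=0$. Then $v_s=u$ and $f=Tf=\lambda(u)X(x,u)$. So $f$ is also a fixed point for $s=0$, which is impossible. At $s=1$ the family is $\lambda(u)X(x,\bar u)$.

**Step 3: remove the centering and the cutoff.** Put $u^s=u-s\bar u(0)$. Use in succession the homotopies
$$\lambda(u^s)\,X(x,\overline{u^s})\qquad\text{and}\qquad\big((1-s)\lambda(u^1)+s\big)\,X(x,\overline{u^1}).$$
A fixed point depends only on $x$. It gives a closed loop $\gamma$, equal to $u^s$ or $u^1$ respectively, with
$$\gamma'=\kappa X(x,\gamma),\qquad\lambda(\gamma)\le\kappa\le1,$$
where either $\kappa=\lambda(\gamma)$ or $\gamma(0)=0$.

The convex hull of $\gamma$ contains $0$. Indeed, the hull of $u$ contains $0$ by (3). So the hull of $u^s$ contains both $-su(0)$ and $(1-s)u(0)$.

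If $\kappa=0$, then $\gamma\equiv0$ and $\lambda(\gamma)=1$, a contradiction. So $\kappa>0$, and it follows that $\gamma$ meets $B_{1/4}$. The path $\Phi_b\circ\gamma$ has constant velocity $\kappa a$ on $[0,t]$, and $\gamma$ has constant velocity $\kappa a$ on $[t,1]$. If $t=1$, then $\gamma$ cannot be closed.

If $t<1$, we are over the collar, so $\Phi_b^{\pm1}$ move points of $B_{1/2}$ by at most $\delta^2$. Hence both arcs stay in $B_{1/2}$, and
$$|\gamma(x)-\gamma(0)-\kappa xa|\le2\delta^2\qquad(0\le x\le1).$$
Thus $\gamma$ has diameter less than $1/8$. Since its hull contains $0$, it lies in $B_{1/8}$. So $\lambda(\gamma)=1$ and $\kappa=1$. Setting $x=1$ gives $\delta'\le2\delta^2$, a contradiction.

The family is now $X(x,w)$, where $w(x)=\int_0^x\bar f$.

**Step 4: solve the ordinary differential equation.** The field $X$ is bounded and uniformly Lipschitz in $v$. Let $\gamma_s:[0,1]\to V$ be the solution of
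$$\gamma_s'=X\big(x,(1-s)w+s\gamma_s\big),\qquad\gamma_s(0)=0.$$
Use the homotopy $f\mapsto\gamma_s'$, which is continuous in $w$ and the parameters by Gronwall's inequality. The path $\gamma_1$ does not depend on $f$, and
$$\gamma_1(1)=\Phi_b^{-1}(ta)+(1-t)a\ne0.$$
At a fixed point we would have $w=\gamma_s$, and hence $w=\gamma_1$. This is impossible because $w(1)=0$.

At $s=1$ the family is the function $\gamma_1'$. Deform it linearly to its mean $\gamma_1(1)$. The mean stays nonzero, so no fixed point occurs. Finally, deform $\gamma_1(1)$ linearly to $\varphi_b^{-1}(a)$. Over the disc this avoids $0$ by (11). Over the collar it avoids $0$ because there $\varphi_b^{-1}(a)=a$ and $|\gamma_1(1)-a|\le\delta^2$. ∎

## 6. Spheres

**Theorem 6.1.** *Let $\xi$ be a $\mathcal G_n$-bundle over $S^{2n}$ with Euler number $e$. Suppose that $n\ge4$, or that $n=2$ and the underlying spherical fibration is stably trivial. Then $3$ divides $e$.*

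*Proof.* **An equivariant Thom space.** By Lemma 2.1, $\xi$ is trivial over each hemisphere. Normalize its clutching function to be the identity at one point, and write $S^{2n-1}=D/\partial D$. This gives a family (8) with $\alpha\equiv1$.

Apply §3.4 to the family of Proposition 5.1, with $F$ large. Write $S^{W\oplus F}$ for the one-point compactification of $W\oplus F$. By (10), $\Theta$ defines a $G$-map
$$S^{2n-1}_+\wedge S^{W\oplus F}\to S^{W\oplus F}$$
that restricts to the projection on $S^{2n-1}_+\wedge S^F$. Form the $G$-spaces
$$Q=S^{W\oplus F}\cup_\Theta\big(D^{2n}_+\wedge S^{W\oplus F}\big),\qquad i:\ Q_0=S^{2n}_+\wedge S^F\hookrightarrow Q.$$

By Proposition 5.1, $\Theta$ is homotopic through maps satisfying (10) to $(ta,f)\mapsto(t\varphi_b^{-1}(a),f)$. So, forgetting the action, $i$ is equivalent to the $F$-fold suspension of the zero section $S^{2n}_+\to\mathrm{Th}(\xi)$.

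**Its K-theory.** We use equivariant complex K-theory and its Thom isomorphism [Se]. Let $R(G)=\mathbb Z[L]/(L^3-1)$. Write $\tau$ for Thom classes of representations, and $\beta$ for a generator of $\widetilde K(S^{2n})$. Choose conventions so that a line $\ell$ has Euler class $1-\ell$. Then $W$ has Euler class $\Lambda=(1-L)^n$.

We have $Q/S^{W\oplus F}=S^{2n}\wedge S^{W\oplus F}$. So $\widetilde K_G(Q)$ is free over $R(G)$ on a class $U$ restricting to $\tau_{W\oplus F}$ and the pullback $U'$ of $\beta\tau_{W\oplus F}$. For some $c\in R(G)$,
$$i^*U=(\Lambda+c\beta)\,\tau_F,\qquad i^*U'=\Lambda\beta\,\tau_F.\tag{13}$$

View elements of $R(G)$ as characters. Then
$$c(1)=\pm e.\tag{14}$$
To see this, forget the action. The Chern character of $U$ is the cohomological Thom class plus a multiple of the top class of $Q$. The top class restricts to zero on $Q_0$, and the Thom class restricts to the suspended Euler class. Comparing with (13) gives (14).

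**An Adams operation.** The operation $\psi^4$ acts trivially on $R(G)$, and $\psi^4\beta=4^n\beta$. For a representation $E$ we have $\psi^4\tau_E=\rho_E\tau_E$, where $\rho_E$ is the product of $1+\ell+\ell^2+\ell^3$ over the line summands $\ell$ of $E$. Hence
$$\psi^4U=\rho_W\rho_F\,U+r\,U'$$
for some $r\in R(G)$. Apply $i^*$, use (13), and compare coefficients of $\beta\tau_F$. This gives
$$\rho_F\,(4^n-\rho_W)\,c=r\,\Lambda.$$

Evaluate at a generator $g\in G$, and put $\zeta=L(g)$. We have $\rho_W(g)=1$ and $\rho_F(g)=4^d$, where $d=\dim_{\mathbb C}F^G$. So in $\mathbb Z[\zeta]$,
$$4^d\,(4^n-1)\,c(g)=r(g)\,(1-\zeta)^n.\tag{15}$$

Let $\mathrm{val}$ be the valuation at the prime $1-\zeta$, so that $\mathrm{val}(3)=2$. The values of any element of $R(G)$ at $g$ and at $1$ are congruent modulo this prime.

Suppose that $3\nmid e$. Then $\mathrm{val}(c(g))=0$ by (14). The 3-adic valuation of $4^n-1$ is $1+v_3(n)$. So (15) gives
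$$2+2v_3(n)=n+\mathrm{val}(r(g)).$$
For $n\ge4$ this is impossible, because $n>2+2v_3(n)$.

For $n=2$ it gives $\mathrm{val}(r(g))=0$, so $3\nmid r(1)$. On the other hand, $\xi$ is stably trivial and $F$ is large. So, forgetting the action, $Q$ retracts onto $S^{W\oplus F}=S^{2k}$. Write $U=U_0+mU'$, where $m\in\mathbb Z$ and $U_0$ is pulled back by the retraction. Then $\psi^4U_0=4^kU_0$ and $\psi^4U'=4^{k+2}U'$. Hence $r(1)=15\cdot4^km$, which is divisible by $3$. This contradiction completes the proof. ∎

*Proof of Theorem A.* A topological symplectic structure on $S^{2n}$ would make its tangent microbundle a $\mathcal G_n$-bundle. That microbundle depends only on the topological manifold, so it underlies the usual $TS^{2n}$. It is therefore stably trivial and has Euler number $2$. For $n=2$ or $n\ge4$ this contradicts Theorem 6.1.

Now let $M$ be a closed simply connected $\mathbb F_3$-homology sphere of dimension $2n\ge8$. Its Euler characteristic is $2$. Serre's Hurewicz theorem modulo finite groups of order prime to $3$ gives a map $h:S^{2n}\to M$ of degree prime to $3$. If $M$ were topological symplectic, $h^*\tau_M$ would be a $\mathcal G_n$-bundle with Euler number $2\deg h$. This again contradicts Theorem 6.1. ∎
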